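# Asynchronous Byzantine Agreement with Optimal Resilience in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Byzantine agreement in the asynchronous full-information model. An unbounded adversary sees every message and coin, schedules the network, and controls a fixed set of $t$ of the $n$ players. Polylogarithmic latency is known for $t\le(1/3-\varepsilon)n$, with error $1/\mathrm{polylog}\,n$ [KKKSS10]. At the optimal resilience $t<n/3$, the best known latency is $\tilde O(n^{12})$ [HPZ22].

We give a protocol for every $t<n/3$ that never violates agreement or validity and, with probability $1-\delta$, finishes in time $\log n\cdot(\log\log n+\log(1/\delta))^{O(1)}$. In particular, it has polylogarithmic latency with high probability. We also obtain committee election and leader election at the same resilience.

The usual route to fast agreement is a common coin. We prove that when $n=3t+1$, no common coin with constant fairness can terminate with probability $1-o(1)$. Our protocol instead *condenses* the players' randomness and uses it to sample committees, following the treatment of online adversarial sources in [CGRS24].

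## 1 Introduction

Byzantine agreement asks a group of players to reach a common decision although some of them are working against it [PSL80]. In an asynchronous network no deterministic protocol can do this [FLP85], and no protocol at all can do it once a third of the players are faulty [BT85]. Randomized protocols reach the one-third threshold [Bra87], and they are fast when players can keep secrets from the adversary. This paper concerns the model in which they cannot.

**Definition 1.1 (Asynchronous full-information model).** There are $n\ge4$ players, connected pairwise by authenticated channels. Before the execution, a computationally unbounded adversary chooses at most $t$ *bad* players, which it controls. The others are *good*. The adversary sees every message and every random draw as soon as it is made, and it chooses when each message arrives. Good players start at time $0$, compute instantly, and have no clocks. A message between good players arrives within one unit of time.

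Delays have no lower bound, so the last condition fixes the unit of time without restricting the order of delivery. The adversary is called *static* because it chooses the bad players in advance. Its scheduling is fully adaptive.

**Definition 1.2 (Byzantine agreement).** Each good player has an input bit and tries to decide a bit. *Agreement* requires that no two good players decide differently. *Validity* requires that a bit decided by a good player is the input of some good player.

The extremal case $n=3t+1$ has two obstacles that disappear when $t\le(1/3-\varepsilon)n$. First, even a perfectly random committee is at least one-third bad with constant probability, so it cannot run agreement by itself. Second, the adversary can delay $t$ good players, which leaves the good players a majority of one among those who are heard.

**Our results at a glance.** We show that neither obstacle prevents fast agreement. For every $t<n/3$, agreement is possible in polylogarithmic time with high probability, and a good leader can be elected with constant probability. The second obstacle does rule out a common coin.

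### On the Role of Condensing

Chattopadhyay, Gurumukhani, Ringach and Servedio [CGRS24] study sequences of blocks in which bad blocks may depend on earlier ones. In many regimes no uniform bit can be extracted from such a source, but it can still be condensed into a string with high min-entropy. They use a condensed string to drive a sampler, and they repeat this to pass from $n$ indices to about $\log n$ and then about $\log\log n$. An adversary with few remaining choices can only multiply the failure probability by the number of those choices.

We carry this idea into an asynchronous network. It fits because condensing, unlike coin flipping, does not need a good majority among the players who are heard.

### 1.1 Previous Work

**Static adversaries.** The closest work is by Kapron, Kempe, King, Saia and Sanwalani [KKKSS10], who tolerate $t\le(1/3-\varepsilon)n$ for any constant $\varepsilon>0$. They obtain:

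- agreement in polylogarithmic time with error $1/\mathrm{polylog}\,n$;
- agreement in quasipolynomial time with error $1/\mathrm{poly}(n)$;
- leader election with constant success probability.

When their agreement protocols err, the players may deadlock or disagree. In synchronous networks, Goldwasser, Pavlov and Vaikuntanathan [GPV06] achieve $O(\varepsilon^{-2}\log n)$ expected rounds, also with an $\varepsilon$ loss in resilience.

**Adaptive adversaries.** Bracha's protocol [Bra87] tolerates $t<n/3$ in exponential expected time. King and Saia [KS16] obtained polynomial time for a small constant fraction of bad players. Huang, Pettie and Zhu [HPZ22] obtained latency $\tilde O(n^4/\varepsilon^8)$ for $n=(3+\varepsilon)t$, which is $\tilde O(n^{12})$ at $n=3t+1$. To our knowledge this is the best previous bound at $n=3t+1$ even for a static adversary. Running their protocol inside an elected committee does not help there, because of the first obstacle above. Against adaptive corruption, polynomial latency is necessary [Asp98, AC08, Efr26].

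### 1.2 This Work: New Protocols

Write $\Lambda=\log\log n+\log(1/\delta)$.

**Theorem 1 (Agreement).** *For all $t<n/3$ and $0<\delta<1/2$, there is a protocol that satisfies agreement and validity in every execution. Against every adversary, with probability at least $1-\delta$, all good players decide by time $\Lambda^{O(1)}\log n$. Computation and communication are polynomial in $n/\delta$.*

| Protocol | Resilience | Adversary | Latency | Error |
|---|---|---|---|---|
| [Bra87] | $t<n/3$ | adaptive | $2^{\Theta(n)}$ expected | $0$ |
| [HPZ22] | $t<n/3$ | adaptive | $\tilde O(n^{12})$ expected | $0$ |
| [KKKSS10] | $t\le(1/3-\varepsilon)n$ | static | $\mathrm{polylog}\,n$ | $1/\mathrm{polylog}\,n$ |
| [KKKSS10] | $t\le(1/3-\varepsilon)n$ | static | quasipolynomial | $1/\mathrm{poly}(n)$ |
| Theorem 1 | $t<n/3$ | static | $\log n\cdot\mathrm{poly}(\log\log n)$ | $1/\mathrm{polylog}\,n$ |
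| Theorem 1 | $t<n/3$ | static | $\mathrm{polylog}\,n$ | $1/\mathrm{poly}(n)$ |

The protocol is Monte Carlo: with probability at most $\delta$, some good players may never decide. The hidden exponent is large, and we have not tried to optimize it.

The *bad fraction* of a list of players is the fraction of its entries that are bad.

**Theorem 2 (Committee election).** *For all $t<n/3$ and $0<\delta<1/2$, there is a protocol in which good players output a list of at most $\Lambda^{O(1)}$ players and never output different lists. With probability at least $1-\delta$, they all output by time $\Lambda^{O(1)}\log n$ and the list has bad fraction at most $t/n+0.01$.*

**Theorem 3 (Leader election).** *There is an absolute constant $c>0$ such that for all $t<n/3$ there is a protocol in which good players never output different leaders, and with probability at least $c$ they all output a good leader by time $\log n\cdot\mathrm{poly}(\log\log n)$.*

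### 1.3 Limits on Common Coins

A common coin has *fairness* $p$ if, for each bit $b$ and every adversary, all good players output $b$ with probability at least $p$.

**Theorem 4.** *Let $n=3t+1$. Consider a common coin in which each step makes one draw from a finite distribution. If against every adversary all good players output with probability at least $1-\delta$, then its fairness is at most $\sqrt{\delta+6/n}$.*

This holds regardless of latency. It is consistent with Theorem 3, since the players cannot safely wait for a leader to flip a coin.

## 2 Proof Overview

### 2.1 Sampling by Condensing

Our small groups, called *panels*, only supply randomness. All $n$ players carry out every broadcast and vote on a panel's behalf. A panel of size $k$ therefore needs only $3k/5$ good members. We can wait for that many members, of whom as few as $k/5$ may be good.

Each member posts a random block. The scheduler is stronger than the online adversary of [CGRS24], because it can suppress a good block after seeing it. We therefore have each member post $3k+1$ blocks in sequence, forming a column of a table. At most one block per column can be drawn but suppressed, so some row has no suppressed block. The choice of that row costs only a factor $3k+1$ in failure probability.

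We then apply the condenser and sampler of [CGRS24], which build on Russell and Zuckerman [RZ01]. Two applications produce a list much shorter than $k$. Its bad fraction is about $t/n$, even if most of the row was written by bad players.

We arrange panels in $O(\log n)$ levels, as in the tournaments of [KSSV06, KKKSS10]. Each panel samples its successors afresh from *all $n$ players*, so losses do not accumulate from one level to the next.

### 2.2 Agreement with a Panel

The players must agree on which row to use, and this agreement must take only $\mathrm{poly}(k)$ time. We use the blackboard of [KS16, Kim20, HPZ22] and the idea from [HPZ22] of lowering the weights of correlated pairs. Two changes let the method work when bad members outnumber the good members who are heard.

First, the players run approximate agreement before each coin flip and compare the result with a random threshold, as in [FLL21]. To keep them divided, the adversary must steer a weighted sum to a target fixed *before* the coins are drawn. This forces a negative correlation between some good member and some bad member. Second, the players wait for a weighted set of members, with a threshold that follows the weights.

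### 2.3 The Lower Bound for Coins

Delay $t$ good players, and split the rest into two teams of size $t$ and one extra player. Without the extra player, one team could nearly force an outcome. A quadratic version of online influence [CGRS24] shows that a randomly chosen extra player changes little.

### 2.4 Organization

Section 3 gives preliminaries. Section 4 proves Theorems 1 and 2 from two tools, which Section 5 constructs. Sections 6 and 7 prove Theorems 3 and 4, and Section 8 lists open problems.

## 3 Preliminaries

Logarithms are base $2$, and $t<n/3$ throughout. Every protocol instance has its own tags and its own independent randomness. Players follow the message-triggered rules of every instance from time $0$, including before they have an input and after they have an output. Malformed messages are ignored.

### 3.1 Broadcast and Approximate Agreement

**Fact 3.1 (Reliable broadcast [Bra87]).** *There is a deterministic broadcast protocol in which a good player delivers at most one message per sender and tag. If the sender is good, only its message is delivered, and all good players deliver it within time $3$. If any good player delivers a message at time $\tau$, all good players deliver the same message by time $\tau+2$.*

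We also use the last stage of that protocol separately. Suppose all good players who *propose* a value propose the same value $V$. To *announce* it, a player sends $V$ to everyone when it proposes $V$ or has received $V$ from $t+1$ players. It *learns* $V$ on receiving it from $2t+1$ players. Then:

- a good player learns only a value that some good player proposed;
- if one good player learns $V$ at time $\tau$, all do by time $\tau+2$;
- if all good players propose by time $\tau$, all learn $V$ by time $\tau+1$.

The next lemma iterates the standard echo technique of [MMR15, ABY22].

**Lemma 3.2 (Approximate agreement).** *For every $r\ge1$ there is a deterministic protocol $\mathsf{Approx}_r$ with inputs in $\{0,1\}$. In every execution, good outputs lie in the convex hull of the good inputs and differ by at most $2^{-r}$. If all good players have inputs by time $\tau$, they all output by time $\tau+4r$.*

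*Proof.* It suffices to halve the distance in time $4$ when the good inputs lie in a two-element set $\{p,q\}$. Each player does the following.

1. It echoes its input, and any value echoed by $t+1$ players.
2. It approves any value echoed by $n-t$ players, and votes for the first value it approves.
3. Once it has an input, it outputs $u$ on receiving $n-t$ votes for $u$, or the midpoint of two approved values, whichever becomes possible first.

Good players echo only good inputs. Two sets of $n-t$ voters share a good player, so $p$ and $q$ cannot both be output. The outputs therefore lie in $\{p,\frac{p+q}2\}$ or in $\{\frac{p+q}2,q\}$.

Some value is the input of $t+1$ good players, so all good players vote by time $\tau+2$. If their votes coincide, they all output by time $\tau+3$. Otherwise each of $p,q$ was echoed by $n-2t>t$ good players by time $\tau+2$, and all good players approve both by time $\tau+4$. ∎

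### 3.2 Seats and Panels

**Definition 3.3.** A *seat* is a position whose *occupant* is a player. Good players may learn the occupant during the execution. They all learn the same occupant, and they do so within time $2$ of the first one to learn it. A seat may stay empty.

A seat is *honest* if it ever gets a good occupant. It is *ready at time $\tau$* if it is honest and all good players know its occupant by then.

A *panel* is a tuple of $k$ seats. It is *ready at time $\tau$* if at least $3k/5$ of its seats are.

The entries of an announced list of players are seats. A panel may repeat a seat, in which case the occupant acts independently in each position. All panels have size $k\ge k_0$ for a sufficiently large absolute constant $k_0$. Inequalities between functions of $k$ are asserted for such $k$.

### 3.3 Hitting Sets, Extractors and Expanders

**Fact 3.4 ([LLSZ97]).** *For $a,d\ge2$ and $\sigma>0$, one can construct in time $\mathrm{poly}(a,d,1/\sigma)$ a set $\mathcal H\subseteq[a]^d$ of size $(a\log d/\sigma)^{O(1)}$ that meets every product set $R_1\times\dots\times R_d\subseteq[a]^d$ of density at least $\sigma$.*

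**Fact 3.5 ([GUV09]).** *For all $\ell\le s$ and $\varepsilon>0$, there is an efficiently computable $\mathsf{Ext}:\{0,1\}^s\times[D]\to\{0,1\}^{\lceil\ell/2\rceil}$ with $D\le(s/\varepsilon)^{O(1)}$ such that the following holds. If $\mathbf Y$ has min-entropy at least $\ell$ and $\mathbf J\in[D]$ is uniform and independent, then $\mathsf{Ext}(\mathbf Y,\mathbf J)$ is $\varepsilon$-close to uniform.*

**Fact 3.6 (see [Alo21]).** *There is a constant $\Delta$ such that for every sufficiently large $N$ one can efficiently construct a $\Delta$-regular graph on $N$ vertices whose nontrivial normalized eigenvalues have absolute value at most $1/400$.*

We also use Azuma's inequality. A martingale with at most $N$ steps, each of absolute value at most $a$, ends at distance more than $x$ from its start with probability at most $2\exp(-x^2/(2Na^2))$.

## 4 Agreement and Committee Election for $t<n/3$

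The proofs of Theorems 1 and 2 rest on two tools. Each comes with a success event whose probability bound holds unconditionally, even if the panel never becomes ready. The first tool turns a panel into an agreement protocol for all $n$ players.

**Lemma 4.1.** *For every panel of size $k$ there is a protocol $\mathsf{Agree}$ that satisfies agreement and validity in every execution, even if some good players never get inputs. There is an event of probability at least $1-2^{-k}$ on which the following holds for all $\tau$. If all good players have inputs by time $\tau$ and the panel is ready at time $\tau$, then all good players decide by time $\tau+O(k^{24})$.*

*The probability bound remains valid if all randomness outside this instance is fixed in advance.*

The second tool uses a panel to shorten a list of players.

**Lemma 4.2.** *There is an integer constant $C\ge1$ such that the following holds. For every panel of size $k$ and all integers $L\ge1$ and $\ell\ge4\log(kL)$, there is a protocol $\mathsf{Sample}_\ell$. Good players join it with a common list $U$ of $L$ players. In every execution, all good players who output do so with the same list $U'$, whose length depends only on $\ell$ and is at most $\ell^C$.*

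*There is an event of probability at least $1-2^{-\ell}-4k2^{-k}$ on which the following holds for all $\tau$. If all good players join by time $\tau$ and the panel is ready at time $\tau$, then they all output by time $\tau+O(k^{24})$, and the bad fraction of $U'$ exceeds that of $U$ by at most $1/\ell$.*

We prove Lemma 4.2 in Section 5.1 and Lemma 4.1 in Section 5.2. Local computation is $\mathrm{poly}(n,k)$ for $\mathsf{Agree}$ and $\mathrm{poly}(n,k,2^\ell)$ for $\mathsf{Sample}_\ell$.

### 4.1 Grouping Seats into Panels

**Lemma 4.3.** *Let $N\ge k$, with $k$ a multiple of $\Delta$. From $N$ seats one can form $M\le2\Delta N/k$ panels of size $k$ with the following property. For every set $A$ of at most $0.38N$ seats, at most $M/100$ panels have more than $2k/5$ positions in $A$.*

*Proof.* Identify the seats with the vertices of the graph from Fact 3.6. Put $q=k/\Delta$ and $M=\lceil N/q\rceil$. Cover the vertices by $M$ blocks of $q$ vertices, using each vertex at most twice. A panel is the concatenation of the neighborhoods of the vertices in one block.

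Let $\alpha=|A|/N$, and let $a(v)$ be the fraction of neighbors of $v$ in $A$. With $\theta=1/400$, the eigenvalue bound gives $\sum_v(a(v)-\alpha)^2\le\theta^2N/4$. By convexity, the squared deviations from $\alpha$ of the panels' fractions sum to at most $\theta^2N/(2q)\le\theta^2M/2$. Hence at most $1250\,\theta^2M<M/100$ panels deviate by more than $0.02$. ∎

### 4.2 From $n$ Players to One Panel

*Proof of Theorems 1 and 2.* Let $\lambda=\lceil\Lambda\rceil+\lambda_0$ for a large constant $\lambda_0\ge200$, and let $k=\Delta\lambda^{C+1}$. We choose $\lambda_0$ so that $k\ge k_0$ and $\log k\le\lambda$.

**The task of one panel.** A panel of size between $k$ and $2k$ is used as follows.

1. Run $\mathsf{Sample}_{\ell_1}$ on the list of all $n$ players, with $\ell_1=\lambda+4\lceil\log(2kn)\rceil$. Let $L_1$ be the output length.
2. Run $\mathsf{Sample}_{\ell_2}$ on the result, with $\ell_2=\lambda+4\lceil\log(2kL_1)\rceil$. Let $L_2$ be the output length.
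3. Announce the resulting list, creating $L_2$ new seats.

Since $\log\log n\le\lambda$, we have $\log L_1\le C\log\ell_1=O(\lambda)$, and so $\ell_2=O(\lambda)$. The implied constants depend only on $C$. For large $\lambda_0$ this gives
$$L_2\le\ell_2^C\le\lambda^{C+1}/4=k/(4\Delta).$$

Call the panel *lucky* if the success events of both samplings hold. It is unlucky with probability at most $4\cdot2^{-\lambda}$.

Suppose a lucky panel is ready at time $\tau$. Then all good players learn its list by time $\tau+\tau_*$, where $\tau_*=O(k^{24})$. The list has bad fraction at most $t/n+2/\lambda\le t/n+0.01<0.35$.

**The levels.** Level $0$ has $N_0=n$ seats, with player $i$ in seat $i$. While $N_j\ge k$, form panels from level $j$ by Lemma 4.3, and let level $j+1$ consist of the seats they create. Then
$$N_{j+1}\le\frac{2\Delta N_j}{k}\cdot\frac{k}{4\Delta}=\frac{N_j}2,$$
so we stop at a level $J\le\log n$. The *root panel* contains each seat of level $J$ exactly $\lceil k/N_J\rceil$ times, so its size is between $k$ and $2k$.

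This layout is fixed in advance, and every player joins the first sampling of every panel at time $0$. For Theorem 1, the players run $\mathsf{Agree}$ on their inputs with the root panel. For Theorem 2, the root panel performs steps 1–3 and the players output its list.

**Safety.** By induction on the level and Lemma 4.2, all good proposals in each announcement coincide. The new seats therefore satisfy Definition 3.3 in every execution. The safety claims of both theorems follow from Lemmas 4.1 and 4.2.

**Latency.** By Markov's inequality, the probability that more than $1\%$ of the panels of a given level are unlucky is at most $400\cdot2^{-\lambda}$. Suppose this happens at no level, the root panel is lucky, and the success event of the final $\mathsf{Agree}$ holds. These assumptions fail with total probability at most $405\cdot2^{-\lambda}\log n\le\delta$.

We claim that at most a $0.38$ fraction of the seats of level $j$ are not ready at time $j\tau_*$. This holds for $j=0$. If it holds for $j$, then Lemma 4.3 shows that $99\%$ of the panels formed from level $j$ are ready at time $j\tau_*$. The lemma covers every set $A$, so it does not matter how the adversary chose the seats that are not ready. At time $(j+1)\tau_*$, the fraction of seats of level $j+1$ that are not ready is thus at most $0.01+0.01+0.35<0.38$.

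The root panel is therefore ready at time $J\tau_*$, and both protocols finish by time $O(k^{24}\log n)=\Lambda^{O(1)}\log n$. There are $O(n)$ panels and $2^{\ell_1}=\mathrm{poly}(n/\delta)$, which gives the bounds on computation and communication. ∎

**Remark 4.4.** The root panel can be reused. Once it is ready, each further agreement takes time $\Lambda^{O(1)}$ and fails to terminate with probability at most $2^{-k}$.

## 5 Sampling and Agreeing with a Panel

Both tools use a variant of the blackboard of [KS16, Kim20, HPZ22], in which different players may wait for different sets of columns.

Fix a panel of size $k$, a finite alphabet $\Sigma$, and a number of rows $m$. A good player joins the protocol $\mathsf{Board}$ with a *rule*, which is an upward-closed family of subsets of $[k]$. After joining, a good occupant of seat $i$ draws independent uniform symbols one at a time for the cells $(i,1),(i,2),\dots$ of column $i$. Let $d_i\le m$ be the number it ever draws. A player outputs a *view*, consisting of lengths $h_1,\dots,h_k\in\{0,\dots,m\}$ and symbols for the first $h_i$ cells of each column $i$.

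**Lemma 5.1.** *There is a protocol $\mathsf{Board}$ such that in every execution there are integers $c_1,\dots,c_k\in\{0,\dots,m\}$ with the following properties.*

1. *Every good view has $h_i\in\{c_i,c_i+1\}$ for all $i$, and good views agree on the cells they share. If seat $i$ is honest, then $d_i\in\{c_i,c_i+1\}$ and its cells hold the symbols drawn.*
2. *If a good player outputs, then the rule of some good player contains a set $F$ with $c_i=m$ for all $i\in F$.*
3. *If all good players join by time $\tau$ and each of their rules contains the set of seats ready at time $\tau$, then they all output by time $\tau+6m+4$.*

We prove this in Section 5.3.

### 5.1 Constructing $\mathsf{Sample}$

We first show how to agree on a row from which the scheduler has removed no good symbol.

**Lemma 5.2.** *There is a protocol $\mathsf{Row}$ that runs one board with $3k+1$ rows. In every execution, all good players who output do so with the same row number $r$ and the same vector $x\in(\Sigma\cup\{\bot\})^k$. At least $3k/5$ entries of $x$ are symbols. For an honest seat $i$, the entry $x_i$ is the symbol drawn for cell $(i,r)$ if one is ever drawn, and is $\bot$ otherwise.*

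*There is an event of probability at least $1-4k2^{-k}$ on which the following holds for all $\tau$. If all good players join by time $\tau$ and the panel is ready at time $\tau$, then they all output by time $\tau+O(k^{24})$. This probability bound remains valid if the symbols of the board are fixed in advance.*

*Proof.* Every player uses the rule $|F|\ge3k/5$. Call row $r$ *clean* in a view if no length $h_i$ equals $r-1$ or $r$. The players run one instance of $\mathsf{Agree}$ per row, in parallel, and a player inputs $1$ exactly when the row is clean in its view. When all instances have decided, it outputs the first row with decision $1$, writing $\bot$ for the cells missing from its view.

Column $i$ can spoil only rows $c_i$, $c_i+1$ and $c_i+2$. Some row is therefore clean in every good view, and by validity its decision is $1$. By agreement, all good players choose the same row $r$.

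By validity again, $r$ is clean in some good view. For each $i$, that view has $h_i\ge r+1$ or $h_i\le r-2$, so $c_i\ge r$ or $c_i\le r-2$. In the first case, cell $(i,r)$ is in every good view. In the second case it is in no good view, and a good occupant never draws it, since $d_i\le c_i+1<r$.

Property 2 of Lemma 5.1 gives $3k/5$ columns of the first kind. The remaining claims follow from property 3 and a union bound over the $3k+1$ instances of Lemma 4.1. ∎

We now condense this row and apply a sampler, using the construction of [RZ01] in the form given in [CGRS24].

*Proof of Lemma 4.2.* Let $\Sigma=[k]^{10\ell}$, so that a full row is a point of $[k]^{10k\ell}$. Take $\mathcal H\subseteq[k]^{10k\ell}$ from Fact 3.4 with $\sigma=4^{-10\ell}$. Since $\ell\ge\log k$, we have $|\mathcal H|\le2^{s}$ with $s=C_1\ell$ for an absolute constant $C_1$. Identify $\mathcal H$ with a subset of $\{0,1\}^s$.

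Take $\mathsf{Ext}$ from Fact 3.5 with $\varepsilon=1/(2\ell)$, so that $D\le\ell^C$. For $y\in\mathcal H$, let $U_y$ list the entries of $U$ at the positions $1+(\mathsf{Ext}(y,j)\bmod L)$, for $j\in[D]$.

The protocol runs $\mathsf{Row}$ and replaces each $\bot$ by the all-ones symbol, obtaining $x\in[k]^{10k\ell}$. It finds the first $y\in\mathcal H$ that differs from $x$ in every coordinate, and outputs $U_y$. Such a $y$ exists, because the points that differ from $x$ everywhere form a product set of density $(1-1/k)^{10k\ell}\ge\sigma$. All good players compute the same list.

Call $y$ *poor* if the bad fraction of $U_y$ exceeds that of $U$ by more than $1/\ell$. There are fewer than $2^\ell$ poor points. Otherwise a uniform poor point would have min-entropy at least $\ell$, and with a uniform $j$ it would select a position whose distance from uniform is at most
$$\frac1{2\ell}+L\,2^{-\ell/2}\le\frac1{2\ell}+2^{-\ell/4}\le\frac1\ell.$$
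This contradicts the definition of a poor point.

The set of poor points is fixed when the first good player joins, before any good occupant draws a symbol. Say that a symbol drawn for seat $i$ *vetoes* $y$ if it agrees with the $i$-th block of $y$ in some coordinate. Given the past, each draw fails to veto $y$ with probability $(1-1/k)^{10\ell}$, whichever seat makes it.

Fix a poor $y$ and a row. The probability that good occupants make at least $\lceil k/5\rceil$ draws for that row, and that none of the first $\lceil k/5\rceil$ vetoes $y$, is at most $e^{-2\ell}$. The probability that this happens for some poor $y$ and some row is at most
$$(3k+1)\,2^\ell e^{-2\ell}\le2^{-\ell}.$$
The success event is that it happens for none, and that the event of Lemma 5.2 holds.

If the panel is ready, at most $2k/5$ of its seats are not honest. The chosen row then has at least $k/5$ symbols drawn by good occupants, and it contains every such symbol ever drawn for that row. On the success event these symbols veto every poor point, so the selected $y$ is not poor. ∎

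### 5.2 Constructing $\mathsf{Agree}$

Each player keeps a bit, initially its input, and weights $w_1,\dots,w_k$, initially $1$. Write $w(F)=\sum_{i\in F}w_i$. The protocol has $k^6$ *epochs*, each consisting of $T=k^{12}$ *phases*. In phase $s$ a player does the following.

1. Run $\mathsf{Approx}_k$ on the current bit, obtaining $\mu$. If $\mu\in\{0,1\}$, decide $\mu$ unless already decided. In either case continue, with $z=2k^5(2\mu-1)$.
2. Join a new board with $m=k^6$ rows and alphabet $\{-1,1\}$, using the rule
$$w(F)\ge w([k])/2+k/10.$$
3. Let $X_i(s)$ be the sum of column $i$ in the view, clipped to $[-k^4,k^4]$. Set the bit to $1$ if $z+\sum_iw_iX_i(s)\ge0$, and to $0$ otherwise.

At the end of an epoch, a player *flags* a pair $\{i,j\}$ of distinct seats if
$$w_i,w_j\ge\frac1{8k^3}\qquad\text{and}\qquad\sum_sX_i(s)X_j(s)\le-\frac{Tk^5}8.$$
Here and below, $\sum_s$ runs over the phases of one epoch. For each pair, in parallel, the players run $\mathsf{Approx}_k$ with input $1$ if they flagged it and $0$ otherwise. A player with outputs $y_{ij}=y_{ji}$ lowers each $w_i$ by $\gamma\sum_{j\ne i}y_{ij}$, where $\gamma=1/(16k^4)$.

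We prove Lemma 4.1 through four claims. A superscript indicates the player who holds a value.

**Claim 5.3.** *In every execution, the weights of good players lie in $[0,1]$. In any one epoch, two good players' weights for a seat differ by at most $\zeta=k^32^{-k}$. Agreement and validity hold.*

*Proof.* Each epoch adds at most $\gamma k2^{-k}$ to the difference, which gives the bound $\zeta$.

Weights never increase, and in one epoch a weight falls by at most $\gamma k=1/(16k^3)$. If $w_i^v$ falls, then some good player $u$ flagged a pair containing $i$. Before the update we therefore have $w_i^v\ge w_i^u-\zeta\ge1/(16k^3)$, so the weight stays nonnegative.

It follows that $|\sum_iw_iX_i(s)|\le k^5$. Suppose a good player obtains $\mu=1$ in some phase. Every good player in that phase has $\mu\ge1-2^{-k}$, and hence $z>k^5$. None of them decides $0$, and all who finish the phase set their bit to $1$. By induction, every later $\mu$ equals $1$. The case $\mu=0$ is symmetric. Applying this to the earliest phase with a decision proves agreement. If all good inputs equal $b$, then $\mu=b$ in the first phase, which proves validity. ∎

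Let $S_i(s)$ be the sum of all symbols that a good occupant of seat $i$ ever draws in phase $s$, and let $d_i(s)$ be their number. Both are $0$ if seat $i$ is not honest. Let $z_s$ be the value of $z$ at the first good player to compute it in phase $s$, or $0$ if there is none. The value $z_s$ is fixed before any good occupant draws a symbol in phase $s$.

Let $\mathcal E$ be the event that $|S_i(s)|\le k^4$ for all $i$ and $s$, and that for every epoch and all $i\ne j$, the three sums
$$\sum_sS_i(s)S_j(s),\qquad\sum_s\big(S_i(s)^2-d_i(s)\big),\qquad\sum_sS_i(s)z_s\tag{1}$$
have absolute value at most $Tk^4$.

**Claim 5.4.** *$\Pr[\mathcal E]\ge1-2^{-k}$, even if all randomness outside this instance is fixed in advance.*

*Proof.* Follow each quantity as symbols are drawn, in the order of the execution. The quantity $S_i(s)$ is a martingale with at most $m$ steps of size $1$. It violates its bound with probability at most $2e^{-k^2/2}$.

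When seat $i$ draws a symbol $\xi$ in phase $s$, the sums in (1) change by $\xi S_j(s)$, $2\xi S_i(s)$ and $\xi z_s$, respectively, using the values just before the draw. Draws by seat $j$ change the first sum symmetrically. Each sum is therefore a martingale with at most $2Tm$ steps of size at most $2m$, however the phases are interleaved. It violates its bound with probability at most
$$2\exp\left(-\frac{T^2k^8}{16Tm^3}\right)=2e^{-k^2/16}.$$
A union bound over $\mathrm{poly}(k)$ quantities proves the claim. ∎

From now on, assume that $\mathcal E$ holds, that all good players have inputs by time $\tau$, and that the panel is ready at time $\tau$. Let $G$ be the set of seats ready at time $\tau$, and let $\overline G=[k]\setminus G$. By Lemma 5.1, and because clipping does not increase distances, good players $u,v$ satisfy
$$|X_j^u(s)-X_j^v(s)|\le1\ \ (j\in[k]),\qquad|X_i^v(s)-S_i(s)|\le1\ \ (i\in G).\tag{2}$$

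**Claim 5.5.** *The weights of every good player always satisfy $w(G)-w(\overline G)\ge k/5$. All good players finish all epochs by time $\tau+O(k^{24})$.*

*Proof.* For distinct $i,j\in G$, inequality (2) and $\mathcal E$ give
$$\sum_sX_i^v(s)X_j^v(s)\ge\sum_sS_i(s)S_j(s)-2Tk^4\ge-3Tk^4>-Tk^5/8.$$
No good player flags such a pair, so $y_{ij}=0$ at every good player. Each decrease of a weight in $G$ is thus matched by an equal decrease outside $G$. The inequality holds initially, so it holds throughout.

Equivalently, $w(G)\ge w([k])/2+k/10$, so $G$ belongs to every good player's rule in every phase. By Lemmas 3.2 and 5.1, each of the $k^{18}$ phases and each weight update adds $O(k^6)$ time. ∎

Call a phase *split* if two good players finish it with different bits.

**Claim 5.6.** *If every phase of an epoch is split, then all good players flag a common pair.*

*Proof.* Fix a good player $p$, and write $w_j$ and $X_j(s)$ for its values. By (2) and Claim 5.3, the quantity that any good player tests in step 3 differs from $z_s+\sum_jw_jX_j(s)$ by at most $4k^52^{-k}+k+\zeta k^5\le2k$. In a split phase, one tested quantity is negative and another is nonnegative. Therefore
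$$\Big|z_s+\sum_jw_jX_j(s)\Big|\le2k.\tag{3}$$

We next find a seat in $G$ that has large weight and draws many symbols. In each phase, Lemma 5.1 gives a good player $u$ and a set $F$ of full columns with $w^u(F)\ge w^u([k])/2+k/10$. Claim 5.5 gives $w^u(\overline G)\le w^u([k])/2-k/10$. Hence $w^u(F\cap G)\ge k/5$, and so $w(F\cap G)\ge k/6$.

Every seat in $F\cap G$ draws $m$ symbols. Summing over the phases and averaging over $G$, we obtain $i\in G$ with
$$w_i\sum_sd_i(s)\ge Tk^6/6.$$
In particular, $w_i\ge1/6$. By $\mathcal E$ and (2),
$$w_i\sum_sS_i(s)X_i(s)\ge Tk^6/6-2Tk^4.\tag{4}$$

Multiply the expression in (3) by $S_i(s)$ and sum over the epoch. Using $|S_i(s)|\le k^4$ and the bound on the third sum in (1), we get
$$\sum_jw_j\sum_sS_i(s)X_j(s)\le2Tk^5+Tk^4.$$
By (4), the terms with $j\ne i$ sum to at most $-Tk^6/7$. Some $j\ne i$ therefore satisfies
$$w_j\sum_sS_i(s)X_j(s)\le-Tk^5/7.$$
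The sum over $s$ has absolute value at most $Tk^8$, so $w_j\ge1/(7k^3)$. Since $w_j\le1$, that sum is at most $-Tk^5/7$.

Every good player $v$ now has $w_i^v,w_j^v\ge1/(7k^3)-\zeta\ge1/(8k^3)$. By (2), it also has
$$\sum_sX_i^v(s)X_j^v(s)\le-Tk^5/7+2Tk^4\le-Tk^5/8.$$
Thus $v$ flags $\{i,j\}$. ∎

*Proof of Lemma 4.1.* Claim 5.3 gives safety, and Claim 5.4 bounds the probability of the success event $\mathcal E$.

If all good players flag a pair, they all obtain $y_{ij}=1$, and each one's total weight falls by at least $2\gamma$. This can happen in at most $k/(2\gamma)=8k^5<k^6-1$ epochs. By Claim 5.6, some phase before the last epoch is not split. In the following phase all good players have the same bit, obtain it as $\mu$, and decide. Claim 5.5 bounds the time. ∎

### 5.3 Constructing $\mathsf{Board}$

*Proof of Lemma 5.1.* Cells and acknowledgements are sent by reliable broadcast. Cell $(i,r)$ is *valid* at a player if the player knows the occupant of seat $i$, has delivered that occupant's symbol for the cell, and either $r=1$ or cell $(i,r-1)$ is confirmed there. A valid cell is *confirmed* once the player has delivered acknowledgements of it from $n-t$ players. The protocol is as follows.

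1. A player that has joined and knows that it occupies seat $i$ draws and broadcasts cell $(i,1)$. For $r<m$, it draws and broadcasts cell $(i,r+1)$ when $(i,r)$ is confirmed.
2. Until it *freezes*, a player acknowledges each cell that becomes valid.
3. A player that has joined proposes STOP when the set of columns whose last cell is confirmed belongs to its rule. STOP is announced as in Section 3.1.
4. On learning STOP, a player freezes and sends everyone a *report*, which gives the last row it acknowledged in each column.
5. A player accepts a report when all cells covered by it are valid. Once it has frozen and accepted reports from $n-t$ players, it takes their coordinatewise maximum as its lengths and outputs the corresponding cells.

Let $c_i$ be the largest $r$ such that at least $n-2t$ good players ever acknowledge $(i,r)$, or $0$ if there is none.

*Property 1.* A cell $(i,r)$ that is confirmed at a good player has $r\le c_i$. Hence $h_i\le c_i+1$, and $d_i\le c_i+1$ for honest seats.

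If $c_i\ge1$, any $n-t$ reporters include one of the $n-2t$ good players who acknowledged $(i,c_i)$, because $n>3t$. That player acknowledged the cell before freezing, so $h_i\ge c_i$. A good occupant must have drawn the cell, so $d_i\ge c_i$. The contents of the cells are consistent by Fact 3.1 and Definition 3.3.

*Property 2.* A good player freezes only if some good player proposed STOP. The columns on which that proposal was based have $c_i=m$.

*Property 3.* Suppose no good player freezes by time $\tau+6m$. By induction on $r$, cell $(i,r)$ of each seat ready at time $\tau$ is confirmed at all good players by time $\tau+6r$. All good players then propose STOP by time $\tau+6m$. If instead some good player freezes by that time, the others freeze within time $2$. In both cases all good players freeze by time $\tau+6m+2$.

A cell that is valid at one good player is valid at all of them within time $2$. All good reports are therefore accepted everywhere by time $\tau+6m+4$. ∎

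## 6 Leader Election for $t<n/3$

We shrink the committee to constant size and then let its members vote entries out. The last step is in the spirit of selection with an adversarial majority [Fei99, GVZ06]. It works because the leader need not be among the players who are heard.

*Proof of Theorem 3.* Run Theorem 2 with $\delta=1/4$, obtaining an announced list $U_0$. Let $L_*\ge k_0$ be a large constant, and write $L_i=|U_i|$.

While $L_i\ge L_*$, use the entries of $U_i$ as a panel and run $\mathsf{Sample}_{\ell_i}$ on $U_i$ itself, with $\ell_i=\lceil8\log L_i\rceil$. Announce the result as $U_{i+1}$. Then $L_{i+1}\le\ell_i^C\le\sqrt{L_i}$. For large $L_*$, we therefore have
$$\sum_i1/\ell_i\le0.005\qquad\text{and}\qquad\sum_i\big(2^{-\ell_i}+4L_i2^{-L_i}\big)\le1/4.$$
With probability at least $1/2$, every list in this sequence has bad fraction at most $1/3+0.015<0.35$, and the last list $U$ is learned by time $\log n\cdot\mathrm{poly}(\log\log n)$. Its length is some $L<L_*$.

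Form a panel of size $k=LL_*$ by repeating each entry of $U$ exactly $L_*$ times. Run $\mathsf{Row}$, using as the alphabet all subsets of $[L]$ of size at most $0.35L$. The leader is the entry of $U$ whose position lies in the fewest sets of the chosen row, with ties broken by order. Good players never choose different leaders.

Condition on the history at the moment the first good player learns $U$. Suppose this moment is within the time bound and $U$ has bad fraction at most $0.35$. The panel is ready two time units later, and no randomness of the final $\mathsf{Row}$ has yet been drawn.

Let $A$ be the set of bad positions in $U$, and sample the symbols of the board in advance. With probability at least $2^{-Lk(3k+1)}$, a positive constant, they all equal $A$. Conditioned on this, the event of Lemma 5.2 has probability at least $1/2$.

The chosen row then contains at most $0.35k$ sets from bad occupants and at least $0.6k-0.35k=0.25k$ sets from good ones. Every bad position lies in at least a $0.25/0.6>0.35$ fraction of the sets. The average position lies in at most a $0.35$ fraction of them. The leader is therefore good. ∎

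## 7 Online Influence and the Lower Bound for Common Coins

Saks [Sak89] observed that half of the players can control a coin, and Feige [Fei99] bounded the success probability when the good players have a slim majority. Our argument must also allow the protocol not to terminate, as in two-party coin flipping with aborts [HW11].

*Proof of Theorem 4.* Let $S$ be a set of $t$ players, and let $P$ contain the other $2t+1$. Run $P$ in lock-step rounds with $S$ silent. This is a legal execution with bad set $S$. Hence there is an $R$ such that, with probability at least $1-\delta-1/(t+1)$, all of $P$ outputs within $R$ rounds.

The draws in these rounds form a finite tree, and each inner node belongs to the player who draws there. Label a leaf $\bot$ if some player in $P$ has not output. Otherwise label it with the majority output in $P$.

For $A\subseteq P$ with $|A|=t$ and a bit $b$, let $g_{A,b}(u)$ be the smallest probability of *not* reaching label $b$ from node $u$, when $A$ chooses the outcomes at its own nodes and the other draws are random. An adversary can realize this strategy. It corrupts $A$, fits the $R$ rounds into less than one time unit, and delays all messages from $S$ until they end. A leaf labeled $b$ has a good player who outputs $b$. The fairness is therefore at most $g_{A,b}(\mathrm{root})$.

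Now let all draws be random. For a function $g$ on the nodes, let $\mathrm{Var}_u(g)$ be its variance over the random child of $u$. Let $I_x(g)$ be the expected sum of $\mathrm{Var}_u(g)$ over the nodes of player $x$ on the random path. This is a quadratic version of online influence.

The function $g=g_{A,b}$ takes values in $[0,1]$ and satisfies $g(u)\le\mathbb E[g(\mathrm{child})]$. Hence $\mathbb E[g(\mathrm{child})^2]-g(u)^2\ge\mathrm{Var}_u(g)$, and telescoping gives
$$\sum_{x\in P}I_x(g_{A,b})\le1.\tag{5}$$

Partition $P$ into $A$, $A'$ and $\{x\}$, with $|A|=|A'|=t$. Put $\varphi=g_{A,0}$ and $\psi=g_{A',1}$. At a leaf, $\varphi\psi$ is the indicator of the label $\bot$.

At a node of $A$ or $A'$, one of the two functions is the minimum over the children and the other is the average. Thus $(\varphi\psi)(u)\le\mathbb E[(\varphi\psi)(\mathrm{child})]$. At a node of $x$ both are averages, and bounding their covariance gives
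$$(\varphi\psi)(u)\le\mathbb E[(\varphi\psi)(\mathrm{child})]+\tfrac12\big(\mathrm{Var}_u(\varphi)+\mathrm{Var}_u(\psi)\big).$$
Summing along the random path,
$$\varphi(\mathrm{root})\,\psi(\mathrm{root})\le\delta+\frac1{t+1}+\frac{I_x(\varphi)+I_x(\psi)}2.$$

Choose the partition uniformly at random. Given $A$, the player $x$ is uniform among $t+1$ players, so (5) gives $\mathbb E[I_x(\varphi)]\le1/(t+1)$. The same holds for $\psi$. For some partition, the product at the root is thus at most $\delta+2/(t+1)\le\delta+6/n$. One of its two factors is at most $\sqrt{\delta+6/n}$. ∎

## 8 Open Problems

- For constant error, our latency is $\log n\cdot\mathrm{poly}(\log\log n)$. We prove no lower bound on latency. Is $\Omega(\log n)$ necessary?
- The dependence on $\log(1/\delta)$ is a large polynomial. Can it be made linear?
- All $n$ players take part in every panel's broadcasts. Can the same resilience and latency be achieved with subquadratic communication?
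- The constant in Theorem 3 is tiny. What is the best success probability for leader election at $n=3t+1$?
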